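\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation*}{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\bv}{\mathbf v}
\newcommand{\bg}{\mathbf g}
\newcommand{\bp}{\mathbf p}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title{Stable collapse of magnetic X-points in the 2D cold ideal MHD equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the compressible ideal MHD equations in the plane at zero gas pressure. Dungey proposed in 1953 that a hyperbolic null of the magnetic field collapses into a current sheet. Imshennik and Syrovatskii found exact solutions, of infinite energy, that do so in finite time. We prove that the collapse occurs for a set of smooth finite-energy data which is open among data with two reflection symmetries. The current becomes infinite at the null and nowhere else, while the velocity and the magnetic field stay bounded. The sheet is asymptotically self-similar, with length $(T-t)^{1/2}$ and thickness $(T-t)^{(9+\sqrt{105})/12}$. We also show that a few inequalities on the Taylor coefficients at the null force this singularity in the classical development of the data.
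\end{abstract}

\section{Introduction}

We study a perfectly conducting plasma at zero temperature in the plane. Its motion obeys the compressible ideal magnetohydrodynamic (MHD) equations without gas pressure:
\begin{equation}\label{MHD}
\begin{aligned}
\rho_t+\dv(\rho u)&=0,\\
\rho(u_t+u\cdot\nabla u)&=(\curl B)\times B,\\
B_t&=\curl(u\times B),\qquad \dv B=0 .
\end{aligned}
\end{equation}
The unknowns are the density $\rho>0$, the velocity $u\in\R^2$ and the magnetic field $B\in\R^2$. Write $\theta=\log\rho$ and $B=(-\pa_2\psi,\pa_1\psi)$. With the current $J=\Delta\psi$ and $D=\pa_t+u\cdot\nabla$, the system becomes
\begin{equation}\label{main}
D\theta+\dv u=0,\qquad Du+e^{-\theta}J\,\nabla\psi=0,\qquad D\psi=0 .
\end{equation}
Relative to the fluid, signals travel at most at the Alfv\'en speed $c=|B|/\sqrt\rho$, which vanishes at the zeros of $B$. Such a zero is an \emph{X-point} if it is a nondegenerate saddle of $\psi$. We work with \emph{symmetric} solutions:
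\begin{equation}\label{sym}
\theta,\ \psi \text{ are even in } x_1 \text{ and } x_2,\qquad u_i \text{ is odd in } x_i \text{ and even in the other variable}.
\end{equation}
The origin is then a null at rest, and we normalize $\psi(t,0)=0$.

Dungey \cite{Du} argued that an X-point carrying a current is unstable. The Lorentz force closes the angle between the separatrices, and this in turn increases the current. The mechanism is a standard explanation for the current sheets that precede magnetic reconnection \cite{PF}. Imshennik and Syrovatskii \cite{IS} observed that
\begin{equation}\label{affine}
\rho=\frac{m}{\xi\eta},\qquad u=\Big(\frac{\dot\xi}{\xi}x_1,\frac{\dot\eta}{\eta}x_2\Big),\qquad \psi=\frac12\Big(\frac{x_1^2}{\xi^2}-\frac{x_2^2}{\eta^2}\Big)
\end{equation}
solves \eqref{main} whenever $m>0$ is constant and
\begin{equation}\label{ISode}
m\ddot\xi=-\eta\,(\xi^{-2}-\eta^{-2}),\qquad m\ddot\eta=\xi\,(\xi^{-2}-\eta^{-2}),
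\end{equation}
and that $\xi$ can reach zero at a finite time $T$. These solutions have infinite energy, and the whole plane collapses onto a line at once. The equations \eqref{ISode} hold at the null of every smooth symmetric solution with an X-point, so they bound its lifespan. They do not tell us whether a solution of finite energy can survive until time $T$, since shocks may form first. Nor do they determine the size or shape of the sheet.

These questions have been studied through one-dimensional models, scaling arguments and simulations; see \cite{Fo,MC,TPM}. For incompressible MHD there are obstructions to finite-time collapse at a planar null \cite{Kl,CM}. For compressible MHD, the rigorous results on singularities that we know concern breakdown proved by contradiction \cite{Ra} and shock formation in plane symmetry \cite{ACY}.

The closest earlier work is on gas dynamics. Jang, Liu and Masmoudi \cite{JLM} proved self-similar gradient blowup at a vacuum boundary in one dimension, where the sound speed vanishes linearly. Chen, Shkoller and Vicol \cite{CSV} constructed smooth, radially symmetric implosion profiles for the non-isentropic Euler equations, with explicit exponents, and studied their stability. For flows that depend on $x_1$ only and have $u_2=B_1=0$, the system \eqref{MHD} is non-isentropic gas dynamics with adiabatic exponent $2$. The one-dimensional profile in Lemma \ref{profile} is a planar solution of the kind found in \cite{CSV}, and we claim no novelty for it. Such flows have a neutral line and no X-point.

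Our aim is to show that X-points do collapse in smooth flows of finite energy, and to describe the singularity. The relevant exponents are
\begin{equation}\label{exponents}
\beta=\frac{1+\sqrt{105}}{12}\in(0.93,0.94),\qquad \al=\beta+\frac23=\frac{9+\sqrt{105}}{12}.
\end{equation}
A short form of the result is as follows.

\begin{theorem}\label{thm1}
There are an integer $M_0$ and a set of symmetric data $(\log\rho,u,B)\in H^\infty(\R^2)$ with the following properties. The set is open in the $H^{M_0}$ topology, and it contains compactly supported data. Each of its elements launches a smooth solution of \eqref{MHD} on a finite interval $[0,T)$, with an X-point at the origin. As $t\to T$,
\[
J(t,0)\simeq (T-t)^{-4/3},\qquad \rho(t,0)\simeq(T-t)^{-2/3},
\]
and the angle between the separatrices is comparable to $(T-t)^{2/3}$. The fields $u$ and $B$ remain bounded, and the solution remains bounded in $C^4$ outside every neighborhood of the origin. Finally,
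\[
(T-t)^{4/3}J\big(t,(T-t)^{\al}Y_1,(T-t)^{1/2}Y_2\big)
\]
converges locally uniformly in $Y$ to a profile which is the same for all these solutions, up to constant rescalings.
\end{theorem}

The full statement is Theorem \ref{thm2}. It also covers data that are far from the moment of collapse.

\begin{remark}
Take any smooth symmetric data with an X-point at the origin, with $\nabla u(0)=0$ and with a nonzero current $J(0)$, however small. If two linear forms in $(\nabla^2\theta,\nabla^3u,\nabla^4\psi)(0)$ are positive, then the classical development of the data reaches the singularity of Theorem \ref{thm1}. This holds for suitable perturbations of the static state $\rho=1$, $u=0$, $\psi=\frac12(x_1^2-x_2^2)$ that are arbitrarily small in any $C^n$ norm on the unit disc. For such general data we do not exclude other singularities outside the domain of determinacy in question.
\end{remark}

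\begin{notation*}
We put $h=\nabla\psi$, $Z=(\theta,u,h)$, $s=T-t$ and $\kappa=1/20$. Repeated indices are summed. The function $\chi$ is a smooth radial cutoff, equal to $1$ on the unit disc and supported in the disc of radius $2$. We write $f\simeq g$ if $f/g$ lies between two positive constants.
\end{notation*}

We know of no earlier proof that an X-point collapses in a smooth solution of finite energy. The singularity is also different from \eqref{affine}. It is confined to one point, and the magnetic field stays bounded. Its thickness exponent $\al$ is not visible in \eqref{ISode}, being selected by the next Taylor coefficients.

The method is taken from \cite{JLM}, with the magnetic null in the role of the vacuum boundary. Since all wave speeds vanish at the null, the Taylor coefficients there solve closed ODEs. Since all waves are outgoing in self-similar variables, a remainder that is flat at the null is damped in a singularly weighted norm (see also \cite{CH}). Section \ref{sec2} constructs the profile. We obtain it from a one-dimensional profile by delaying the blowup time quadratically in $x_2$, as is done for Burgers-type singularities in \cite{CGM,BSV}. Section \ref{sec3} solves the ODEs to all orders. Sections \ref{sec4} and \ref{sec5} estimate the remainder, and Section \ref{sec6} concludes.

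Two difficulties are specific to the present problem. First, the density loses a derivative in \eqref{main}, because there is no pressure to control it. We recover this derivative through the good unknown \eqref{good}. Second, the scaling is anisotropic, and the field component that creates the X-point destroys the neutral line of the one-dimensional profile. Its effect turns out to be subcritical, because $\beta<1$. A single weight, adapted to both length scales, then controls the core and the far field together.

We leave open what happens without the symmetry \eqref{sym}, at positive pressure, and after time $T$.

\section{Self-similar reformulation}\label{sec2}

Let $\tau=-\log s$ and $Y=(x_1/s^\al,\,x_2/s^{1/2})$. Given constants $\sigma$ and $b$, define $(\Theta,U,\Psi)(\tau,Y)$ by
\begin{equation}\label{ansatz}
\theta=\tfrac23\tau+\Theta,\qquad u=\sigma x_2e_2+s^{\al-1}U,\qquad \psi=\tfrac b2x_2^2+s^{2\beta}\Psi .
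\end{equation}
With $\ep=s^{\al-1/2}$ and derivatives taken in $Y$, the system \eqref{main} reads
\begin{equation}\label{ss}
\begin{aligned}
&\mathcal D\Theta+\tfrac23+\pa_1U_1+\ep\pa_2U_2+\sigma s=0,\\
&\mathcal DU+(1-\al)U+e^{-\Theta}\mathcal JH+(\sigma sU_2+\sigma^2s^{5/2-\al}Y_2)e_2=0,\\
&\mathcal D\Psi-2\beta\Psi+bs^{7/6-\beta}Y_2U_2+b\sigma s^{2-2\beta}Y_2^2=0,
\end{aligned}
\end{equation}
where
\begin{gather*}
\mathcal D=\pa_\tau+(\al Y_1+U_1)\pa_1+\big((\tfrac12+\sigma s)Y_2+\ep U_2\big)\pa_2,\\
H=\big(\pa_1\Psi,\ \ep\pa_2\Psi+bs^{7/6-\beta}Y_2\big),\qquad \mathcal J=\pa_1^2\Psi+\ep^2\pa_2^2\Psi+bs^{4/3}.
\end{gather*}
Every power of $s$ here has exponent larger than $2\kappa$; the smallest is $2-2\beta>0.12$. Dropping these terms leaves
\begin{equation}\label{limit}
\mathcal D_0\Theta+\tfrac23+\pa_1U_1=0,\quad \mathcal D_0U+(1-\al)U+e^{-\Theta}\pa_1\Psi\,\pa_1^2\Psi\,e_1=0,\quad \mathcal D_0\Psi=2\beta\Psi,
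\end{equation}
with $\mathcal D_0=\pa_\tau+(\al Y_1+U_1)\pa_1+\frac12Y_2\pa_2$.

\subsection{The one-dimensional steady state}

\begin{lemma}\label{profile}
There are functions $(\rho_\star,u_\star,\psi_\star)(S,x)$, smooth on $\{S\ge0,\ x\in\R\}\setminus\{(0,0)\}$, that solve the one-dimensional version of \eqref{main} with $t=-S$ and have the following properties.
\begin{enumerate}
\item They are homogeneous of degrees $-\frac23$, $\al-1$, $2\beta$ under $(S,x)\mapsto(aS,a^\al x)$. They are respectively even, odd and even in $x$, and $\rho_\star>0$.
\item At $S=1$ one has $\log\rho_\star=-x^2+O(x^4)$, $u_\star=-\frac23x+O(x^3)$ and $\psi_\star=\frac{\sqrt2}{6}x^2+O(x^4)$.
\item All characteristics are outgoing: for $x\ne0$,
\begin{equation}\label{outgoing}
\al+\frac{Su_\star}{x}-\frac{S|\pa_x\psi_\star|}{|x|\sqrt{\rho_\star}}\ \ge\ \beta-\frac{\sqrt2}{3}>0.45 .
\end{equation}
\end{enumerate}
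\end{lemma}

\begin{proof}
Let $y=x/S^\al$, and let a prime denote $y\pa_y$. We look for
\[
\rho_\star=S^{-2/3}R(y),\qquad u_\star=\frac xS\big(W(y)-\tfrac23\big),\qquad \pa_x\psi_\star=S^{\al-4/3}\mathcal H(y),\qquad \mathcal H=y\sqrt{QR}.
\]
With $V=\beta+W$, the equations for $\rho$, $\pa_x\psi$ and $u$ are
\[
VR'=-(W+W')R,\quad V\mathcal H'=(\beta-W-W')\mathcal H,\quad VW'=(\tfrac23-W)(\tfrac13+W)-Q\mathcal H'/\mathcal H .
\]
They are equivalent to the first one together with the planar system
\begin{equation}\label{plane}
(V^2-Q)W'=\mathcal N:=V(\tfrac23-W)(\tfrac13+W)-Q(\beta-W),\qquad VQ'=-Q(3W+W').
\end{equation}

\underline{Near $y=0$.} The point $(W,Q)=(0,\frac29)$ is an equilibrium. Its eigenvalues $\Lambda$ solve
\[
(\beta^2-\tfrac29)\Lambda^2-(\tfrac23+\tfrac\beta3)\Lambda-\tfrac23=0 .
\]
Since $18\beta^2-3\beta-13=0$, one root is $2$, with eigenvector $(1,-\frac5{9\beta})$. The other root is negative. On the unstable manifold, $(W,Q)$ is therefore a smooth function of $y^2$. We take the branch with $W>0$, and dilate $y$ so that $W=\frac{2\beta}3y^2+O(y^4)$. Taking $R(0)=1$ gives $\log R=-y^2+O(y^4)$.

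\underline{The global orbit.} The orbit starts in the region $\{0<W<\frac23,\ 0<Q<\frac29,\ \mathcal N>0\}$, where $W'>0$ and $Q'<0$. The line $Q=0$ is invariant. At $W=\frac23$ and $Q>0$ we have $\mathcal N<0$, because $\beta>\frac23$. So the orbit could leave the region only through $\mathcal N=0$. But there $W'=0$ and $\mathcal N'=-(\beta-W)Q'>0$. Hence the orbit stays in the region. Being monotone, it tends to an equilibrium with $W>0$, which must be $(\frac23,0)$. The left side of \eqref{outgoing} equals $\beta+W-\sqrt Q$, so \eqref{outgoing} follows.

\underline{Near $y=\infty$.} Put $\varsigma=y^{-1/\al}=S/x^{1/\al}$ and $P=(W-\frac23,\sqrt Q)$. Then \eqref{plane} takes the form $\varsigma\pa_\varsigma P=P+f(P)$, with $f$ smooth and $f=O(|P|^2)$. Thus $P/\varsigma$ is bounded and solves an ODE that is smooth up to $\varsigma=0$. Since $\varsigma\pa_\varsigma\log R=\al(W+W')/V$ equals $\frac23$ at $\varsigma=0$, the function $\varsigma^{-2/3}R$ is smooth and positive up to $\varsigma=0$. Hence $\rho_\star$, $u_\star$ and $\pa_x\psi_\star$ extend smoothly to $S=0$, $x\ne0$.

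Finally, set $\psi_\star=S^{2\beta}yV\mathcal H/(2\beta)$. The equation for $\mathcal H$ shows that this function has the prescribed $x$-derivative and is transported by $u_\star$. It is smooth on the same set.
\end{proof}

\subsection{Profiles}

Let $\bp=(T,\lambda,\ell,k,\sigma,b)$ with $\lambda,\ell,k>0$, and put $S=s+kx_2^2$. We define
\begin{equation}\label{bar}
(\bar\theta,\bar u,\bar\psi)=\chi(x)\Big(\log(\lambda\rho_\star),\ \ \ell u_\star e_1+\sigma x_2e_2,\ \ \sqrt\lambda\,\ell^2\psi_\star+\tfrac b2x_2^2\Big),
\end{equation}
where the starred functions are evaluated at $(S,x_1/\ell)$, and $\bar Z=(\bar\theta,\bar u,\nabla\bar\psi)$. For $|x|\le1$, the change of variables \eqref{ansatz} turns \eqref{bar} into a steady solution of \eqref{limit}, with
\begin{equation}\label{barTaylor}
\begin{gathered}
\bar\Theta=\log\lambda-\ell^{-2}Y_1^2-\tfrac23kY_2^2+O(|Y|^4),\\
\bar U=-\tfrac23Y_1e_1+O(|Y|^3),\qquad \bar\Psi=\tfrac12\sqrt{2\lambda/9}\,Y_1^2+O(|Y|^4).
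\end{gathered}
\end{equation}

The distance to the singular point, and the weight of a spatial multi-index $\nu$, are
\[
r=\min\big\{1,(S^{2\al}+x_1^2)^{1/(2\al)}\big\},\qquad [\nu]=\al\nu_1+\tfrac12\nu_2 .
\]
For $0<s\le1$ we have $r\ge s$ and
\begin{equation}\label{dr}
|\pa_tr|\le1,\qquad |\pa_1r|\le Cr^{1-\al},\qquad |\pa_2r|\le Cr^{1/2}.
\end{equation}
We write $f=\cO(r^a)$ if $|\pa^\nu f|\le C_\nu r^{a-[\nu]}$ for all $\nu$. By homogeneity and Lemma \ref{profile},
\begin{equation}\label{barbounds}
e^{\pm\bar\theta}=\cO(r^{\mp2/3}),\quad \bar u_1=\cO(r^{\al-1}),\quad \pa_1\bar\psi=\cO(r^{\al-4/3}),\quad \bar u_2,\ \pa_2\bar\psi=\cO(r^{1/2}).
\end{equation}
For a triple $z=(\vartheta,v,g)$ of the same type as $Z$, define the pointwise norms
\[
|z|_j=\sum_{|\nu|\le j}r^{[\nu]}\Big(|\pa^\nu\vartheta|+r^{1-\al}|\pa^\nu v|+r^{4/3-\al}|\pa^\nu g|\Big).
\]

\subsection{Main result}

For even $q\ge0$, the \emph{level $q$} of a symmetric triple $(\theta,u,\psi)$ consists of its Taylor coefficients at the origin of degrees $q$, $q+1$ and $q+2$, respectively. We assume that level $0$ satisfies
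\begin{equation}\label{H}
\pa_1^2\psi>-\pa_2^2\psi>0,\qquad \pa_1u_1\le0\le\pa_2u_2\qquad\text{at }x=0 .
\end{equation}
Every X-point with $J\ne0$ satisfies the first condition, after a change of the sign of $\psi$ and an exchange of the axes if necessary. Level $0$ determines $m$ and initial values for \eqref{ISode} through \eqref{affine}.

\begin{theorem}\label{thm2}
Let smooth symmetric data be given near the origin at $t=0$, satisfying \eqref{H}. Then the solution of \eqref{ISode} reaches $\xi=0$ at a finite time $T$. There are two linearly independent linear forms $K_1,K_2$ on level $2$, depending only on level $0$, such that the following holds for some parameters $\bp$ if $K_1>0$ and $K_2>0$.
\begin{enumerate}
\item[(i)] The data have a unique smooth development on a domain of determinacy $\Omega$. This domain contains $[0,T)\times\{0\}$ and, for some $r_0>0$, the set $\{t<T,\ r<r_0\}$. On the latter set,
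\begin{equation}\label{asymp}
|Z-\bar Z|_4\le Cr^\kappa .
\end{equation}
\item[(ii)] For every $t_0<T$ close enough to $T$, there are compactly supported smooth symmetric data at time $t_0$ which agree with this development near the origin, and whose solution is smooth and satisfies \eqref{asymp} on all of $[t_0,T)\times\R^2$.
\item[(iii)] There is $M_0$ such that all symmetric data in $H^\infty$ that are close enough in $H^{M_0}$ to those of (ii) have solutions with the same two properties, for nearby parameters $\bp$.
\end{enumerate}
\end{theorem}

\begin{remark}
The two forms are computed from linear ODEs, as
\[
K_1=-\tfrac12\lim_{t\to T}s^{2\al}\pa_1^2\theta(t,0),\qquad K_2=-\tfrac12\lim_{t\to T}s\,\pa_2^2\theta(t,0).
\]
Their positivity says that the rescaled density ends up with a nondegenerate maximum at the null.
\end{remark}

\begin{remark}
The symmetry cannot simply be dropped. The computation of Lemma \ref{spectrum} with $(n,j)=(1,0)$ gives the positive eigenvalue $\frac16(1+\sqrt{57})-\beta$, which belongs to a perturbation that breaks \eqref{sym}.
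\end{remark}

\section{Modulation equations at the null point}\label{sec3}

Both $u$ and $\nabla\psi$ vanish at the origin. Hence, when \eqref{main} is expanded in Taylor series, the equations for level $q$ involve only the levels up to $q$. Level $0$ solves \eqref{ISode}. Level $2$ solves a linear homogeneous system whose coefficients depend on level $0$. Each higher level solves a linear system with a source that depends on the lower levels. We study these ODEs on their own, without reference to a solution of the PDE.

\begin{lemma}\label{level0}
Under \eqref{H}, the solution of \eqref{ISode} exists on a finite interval $[0,T)$, and the inequalities \eqref{H} hold strictly for $t>0$. There are constants $\eta_*>0$ and $\dot\eta_*$ such that, with $\xi_*^3=9\eta_*/(2m)$,
\[
\xi=\xi_*s^{2/3}\big(1+O(s^{2/3})\big),\quad s\dot\xi/\xi=-\tfrac23+O(s^{2/3}),\quad \eta=\eta_*+O(s),\quad \dot\eta=\dot\eta_*+O(s^{1/3}).
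\]
\end{lemma}

\begin{proof}
Initially $\xi<\eta$ and $\dot\xi\le0\le\dot\eta$. While $\xi<\eta$ we have $\ddot\xi<0<\ddot\eta\le1/(m\xi)$. So the inequalities persist and become strict, and the solution exists as long as $\xi>0$. By concavity, $\dot\xi$ is bounded above by a negative constant after any positive time, and $\xi$ vanishes at a finite time $T$. Using $\xi$ as the variable of integration, we get $\dot\eta\le C(1+|\log\xi|)$. Thus $\eta$ increases to a finite limit $\eta_*$.

The quantity $\frac m2(\dot\xi^2+\dot\eta^2)-\eta/\xi-\xi/\eta$ is conserved, so
\[
\xi\dot\xi^2=2\eta/m+O\big(\xi(1+\dot\eta^2)\big)\to2\eta_*/m .
\]
Therefore $\xi\simeq s^{2/3}$ and $\ddot\eta=O(s^{-2/3})$, which gives the claims on $\eta$. The last display improves to $\xi\dot\xi^2=2\eta_*/m+O(s^{2/3})$. Integration gives the claims on $\xi$.
\end{proof}

From now on we take
\begin{equation}\label{params}
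\lambda=\frac m{\xi_*\eta_*},\qquad \sigma=\frac{\dot\eta_*}{\eta_*},\qquad b=-\eta_*^{-2}.
\end{equation}
Let $X_q(\tau)$ be level $q$ of $(\Theta,U,\Psi)$, and let $\bar X_q$ be level $q$ of $(\bar\Theta,\bar U,\bar\Psi)$. By Lemma \ref{level0}, the coefficient of $Y_2$ in $U_2$ is $O(s^{7/6-\beta})$, and the coefficient of $Y_2^2$ in $\Psi$ is $O(s^{2-2\beta})$. The other three components of $X_0$ are within $O(s^{2/3})$ of their values in \eqref{barTaylor}, since $\xi_*^{-4}=2\lambda/9$. Hence
\begin{equation}\label{X0}
X_0=\bar X_0+O(s^{2\kappa}).
\end{equation}
Let $L_q$ be the matrix by which the linearization of \eqref{limit} at $\bar X_0$ acts on level $q$.

\begin{lemma}\label{spectrum}
The eigenvalue $0$ of $L_2$ is semisimple and has multiplicity two. The coefficients of $Y_1^2$ and $Y_2^2$ in $\Theta$ are coordinates on $\ker L_2$. The other eigenvalues of $L_2$ are less than $-2\kappa$. For $q\ge4$, all eigenvalues of $L_q$ are less than $-\frac12$.
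\end{lemma}

\begin{proof}
Let $\mathsf m=Y_1^nY_2^j$ with $n,j$ even and $n+j=q$, and put $\mu=n\beta+j/2$. The matrix $L_q$ splits into blocks of three kinds.

The monomial $Y_2\mathsf m$ in $U_2$ has eigenvalue $\al-\frac32-\mu$, which is less than $-0.8$ because $\mu\ge1$. The monomial $Y_2^{q+2}$ in $\Psi$ has eigenvalue $2\beta-1-q/2$. This is less than $-2\kappa$ for $q=2$ and less than $-1$ for $q\ge4$.

The remaining blocks act on perturbations
\[
\Theta=a_1\mathsf m,\qquad U_1=a_2Y_1\mathsf m,\qquad \Psi=\sqrt{2\lambda/9}\,\frac{a_3}{n+2}Y_1^2\mathsf m .
\]
With $\pa=\pa_\tau+\mu$, they read
\[
\pa a_1=-(n+1)a_2,\qquad \pa a_2=\tfrac13a_2+\tfrac29\big(a_1-(n+2)a_3\big),\qquad \pa a_3=-(n+2)a_2 .
\]
Their eigenvalues are $\Lambda-\mu$, where
\[
\Lambda\Big(\Lambda^2-\tfrac13\Lambda-\tfrac29(n^2+3n+3)\Big)=0 .
\]
The roots are $0$, a negative root, and a positive root $\Lambda_n$. We have $\Lambda_0=1$ and $\Lambda_2=2\beta$. For $n\ge4$ the quadratic factor is positive at $\frac34n$, so $\Lambda_n<\frac34n$ and $\Lambda_n-\mu<-0.7$. For $n\in\{0,2\}$, the number $\Lambda_n-\mu$ vanishes if $q=2$ and is at most $-1$ if $q\ge4$. The two smaller roots give eigenvalues at most $-1$.

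Thus $0$ is a simple eigenvalue of each of the blocks $(2,0)$ and $(0,2)$, and of no other. The corresponding eigenvectors have $a_1\ne0$, since otherwise $a_2=a_3=0$.
\end{proof}

\begin{proposition}\label{jets}
Assume \eqref{H}. Then $X_2$ converges as $\tau\to\infty$. Write the $\Theta$-component of its limit as $-K_1Y_1^2-K_2Y_2^2$. Then $(K_1,K_2)$ is a linear map of the initial level $2$ onto $\R^2$. If $K_1,K_2>0$ and we take $\ell=K_1^{-1/2}$ and $k=\frac32K_2$, then for every even $q$ and all initial values of the higher levels,
\begin{equation}\label{jetconv}
|X_q-\bar X_q|+|\pa_\tau X_q|\le C_qs^{2\kappa}.
\end{equation}
On the open set where \eqref{H} is strict and $K_1,K_2>0$, the parameters $\bp$ are continuous and the constants $C_q$ are locally uniform.
\end{proposition}

\begin{proof}
By \eqref{ss} and \eqref{X0},
\[
\pa_\tau X_2=(L_2+E(\tau))X_2,\qquad |E|\le Ce^{-2\kappa\tau}.
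\]
The semigroup $e^{\tau L_2}$ is bounded, so Gronwall's inequality bounds $X_2$. We now apply Duhamel's formula on $\ker L_2$ and on the stable subspace. This gives $X_2=X_2^\infty+O(e^{-2\kappa\tau})$ with $X_2^\infty\in\ker L_2$. If $X_2(\tau_1)\in\ker L_2$, the same argument gives $|X_2^\infty-X_2(\tau_1)|\le Ce^{-2\kappa\tau_1}|X_2(\tau_1)|$. Taking $\tau_1$ large shows that every element of $\ker L_2$ is a limit.

The profile is a steady state of \eqref{limit}, so $\bar X_2\in\ker L_2$. By \eqref{barTaylor} and the choice of $\ell$ and $k$, it has the same coordinates as $X_2^\infty$. Hence $X_2^\infty=\bar X_2$.

Let $q\ge4$, and suppose that \eqref{jetconv} holds for the lower levels. Subtracting the steady equation gives
\[
\pa_\tau(X_q-\bar X_q)=\big(L_q+O(e^{-2\kappa\tau})\big)(X_q-\bar X_q)+O(e^{-2\kappa\tau}).
\]
Since $|e^{\tau L_q}|\le Ce^{-\tau/2}$, we obtain $X_q-\bar X_q=O(e^{-2\kappa\tau})$. At every level, the bound on $\pa_\tau X_q$ then follows from the equation.

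All these estimates, and those of Lemma \ref{level0}, are locally uniform in the initial values. In particular $T-t\le C\xi(t)$ locally uniformly, so $T$ is continuous. The other parameters are locally uniform limits of continuous functions.
\end{proof}

\section{The remainder equations and linear analysis}\label{sec4}

Fix a solution of the modulation equations as in Proposition \ref{jets}, and a large even integer $M$. Let $(P_\Theta,P_U,P_\Psi)$ be the polynomials in $Y$ whose levels are $X_q-\bar X_q$ for $q\le M$. We define
\begin{equation}\label{approx}
(\theta^a,u^a,\psi^a)=(\bar\theta,\bar u,\bar\psi)+\chi(Y)\big(P_\Theta,\ s^{\al-1}P_U,\ s^{2\beta}P_\Psi\big),\qquad Z^a=(\theta^a,u^a,\nabla\psi^a).
\end{equation}
The correction is supported where $r\simeq s$. By \eqref{jetconv}, there is $s_0>0$, depending on $M$, such that
\begin{equation}\label{corr}
|Z^a-\bar Z|_8\le C_Mr^{2\kappa}\le r^\kappa\qquad\text{for }s\le s_0 .
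\end{equation}
We assume $s\le s_0$ throughout, and we shall decrease $s_0$ when needed. \emph{Constants without the subscript $M$ depend only on $\bp$}, and locally uniformly so.

Let $\cR_\theta,\cR_u,\cR_\psi$ be the left sides of \eqref{main} evaluated on \eqref{approx}, and put $\cR=(\cR_\theta,\cR_u,\nabla\cR_\psi)$. Let $Z$ be a smooth symmetric solution, and write $z=Z-Z^a=(\vartheta,v,g)$. The gradient of $D\psi=0$ is $Dh+h_l\nabla u_l=0$. Hence, with $D$ formed from the true velocity,
\begin{equation}\label{diff}
\begin{aligned}
D\vartheta&=-\dv v-v\cdot\nabla\theta^a-\cR_\theta,\\
Dv+e^{-\theta}h\dv g&=-v\cdot\nabla u^a-(e^{-\theta}h-e^{-\theta^a}h^a)\dv h^a-\cR_u,\\
Dg+h_l\nabla v_l&=-v\cdot\nabla h^a-g_l\nabla u^a_l-\nabla\cR_\psi .
\end{aligned}
\end{equation}
We first treat the principal part of the last two equations.

\begin{lemma}[Energy inequality]\label{energy}
Suppose that
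\begin{equation}\label{model}
D\bv+e^{-\theta}h\dv\bg=F,\qquad D\bg+h_l\nabla\bv_l=G,
\end{equation}
and let $e[\bv,\bg]=\rho|\bv|^2+|\bg|^2$. For every locally Lipschitz weight $w\ge0$ for which the terms below are integrable and no boundary terms arise,
\[
\frac d{dt}\int we\le\int\big(Dw+c|\nabla w|\big)e+C\int w\Big(\big(|\nabla u|+\rho^{-1/2}|\nabla h|\big)e+\rho|F||\bv|+|G||\bg|\Big).
\]
\end{lemma}

\begin{proof}
Using $D\theta=-\dv u$, we compute
\[
\pa_te+\dv\big(eu+2(h\cdot\bv)\bg\big)=|\bg|^2\dv u+2\bv_l\,\bg\cdot\nabla h_l+2\rho F\cdot\bv+2G\cdot\bg .
\]
Multiply by $w$, integrate, and use $2|h\cdot\bv||\bg|\le ce$.
\end{proof}

The singular weight is built from
\[
y=\frac{x_1}{S^\al},\qquad \zeta=\frac{kx_2^2}{S}\in[0,1),\qquad \phi=y^2+\zeta,\qquad \omega=\log\big(1+\phi^{-1/(2\al)}\big).
\]
Let $\phi_1=\min\{1,\phi\}$. Where $\phi\le\frac12$ we have $r\simeq S\simeq s$ and $\phi\simeq|Y|^2$. So $e^{\omega}$ is singular at the null, and it is comparable to $1$ outside the core. We work under the a priori bound
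\begin{equation}\label{boot}
|z|_4\le r^\kappa .
\end{equation}
Together with \eqref{barbounds} and \eqref{corr}, it gives
\begin{equation}\label{coef}
\rho\simeq r^{-2/3},\qquad |u_1|+c\le Cr^{\al-1},\qquad |u_2|\le Cr^{1/2},\qquad |\nabla u|+\rho^{-1/2}|\nabla h|\le Cr^{-1}.
\end{equation}

\begin{lemma}[Damping]\label{damping}
Under \eqref{boot}, there is $c_0>0$ such that
\[
|Dr|+c|\nabla r|\le C,\qquad D\omega+c|\nabla\omega|\le-\frac{c_0}{r}+C\quad(x\ne0).
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{dr} and \eqref{coef}. For the second, we have
\begin{equation}\label{dphi}
S\pa_t\phi=2\al y^2+\zeta,\qquad S^\al\pa_1\phi=2y,\qquad S^{1/2}|\pa_2\phi|\le C\zeta^{1/2}(1+y^2),
\end{equation}
and
\begin{equation}\label{domega}
d\omega=-\frac{S\,d\phi}{2\al\,\tilde r\,\phi},\qquad \tilde r:=S\big(1+\phi^{1/(2\al)}\big)\simeq(S^{2\al}+x_1^2)^{1/(2\al)}.
\end{equation}

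Consider first the region $r\le r_1$, where $r_1$ is so small that the region lies in $|x|\le1$. The two quantities
\[
u_1-\bar u_1\qquad\text{and}\qquad e^{-\theta/2}h-e^{-\bar\theta/2}\pa_1\bar\psi\,e_1
\]
vanish at $x=0$. By \eqref{barbounds}, \eqref{corr} and \eqref{boot}, their derivatives of order $|\nu|\le1$ are bounded by $Cr^{\al-1+\kappa-[\nu]}$. Here the transverse field contributes $e^{-\bar\theta/2}\pa_2\bar\psi=\cO(r^{5/6})$, and $\frac56>\al-1+\kappa$. Let $\bar c=e^{-\bar\theta/2}|\pa_1\bar\psi|$. Where $\phi\le\frac12$ we apply the mean value theorem from the origin, and we obtain
\[
|u_1-\bar u_1|+|c-\bar c|\le Cr^{\al-1+\kappa}\phi_1^{1/2}.
\]
In the same way, since $\al-1>\frac12$, we have $|u_2|+c\le Cr^{1/2}\phi_1^{1/2}$. Note also that $(r/S)^{\al-1}\le C(1+|y|)$. By \eqref{dphi},
\begin{align*}
S\big(|u_1-\bar u_1|+|c-\bar c|\big)|\pa_1\phi|&\le Cr^\kappa(1+|y|)\phi_1^{1/2}|y|\le Cr^\kappa\phi,\\
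S\big(|u_2|+c\big)|\pa_2\phi|&\le Cr\,\phi_1^{1/2}\zeta^{1/2}(1+y^2)\le Cr\phi .
\end{align*}
The outgoing property \eqref{outgoing} now gives
\[
S\big(D\phi-c|\nabla\phi|\big)\ge2\Big(\al+\frac{S\bar u_1}{x_1}-\frac{S\bar c}{|x_1|}\Big)y^2+\zeta-Cr^\kappa\phi\ge(0.9-Cr^\kappa)\phi .
\]
Fix $r_1$ so that $Cr_1^\kappa\le0.4$. The claim in this region follows from \eqref{domega}.

In the region $r\ge r_1$ we have $\phi\ge\frac12$, provided $s_0$ is small. Then \eqref{dphi} and \eqref{domega} give
\[
|\pa_t\omega|\le C\tilde r^{-1},\qquad |\pa_1\omega|\le CS\tilde r^{-1-\al},\qquad |\pa_2\omega|\le CS^{1/2}\tilde r^{-1}.
\]
These quantities are bounded, and so are $u$ and $c$.
\end{proof}

\section{Nonlinear analysis}\label{sec5}

We measure one more derivative of $v$ and $g$ than of $\vartheta$. For an integer $N$ to be chosen, set
\[
|z|_*=|z|_6+r^\al\big|(0,\nabla v,\nabla g)\big|_6,\qquad \|z\|^2=\int|z|_*^2\,\mathsf w\,dx,\qquad \mathsf w=e^{N\omega}r^{-2\kappa-\al-1/2}.
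\]
By \eqref{dr}, the function $r$ is comparable to a constant on each rectangle whose sides are small multiples of $r^\al$ and $r^{1/2}$. The embedding $H^2\subset L^\infty$ on these rectangles, together with $\omega\ge0$, gives
\begin{equation}\label{sob}
|z|_4\le Cr^\kappa\|z\|,
\end{equation}
with $C$ independent of $N$. The main estimate is the following.

\begin{proposition}\label{bootprop}
There are $N$, an even integer $M\ge N+6$ and $\delta_0>0$, depending only on $\bp$, and there is $s_0>0$, with the following property. Let $T-s_0\le t_0<T$. Let symmetric data in $H^\infty$ be given at time $t_0$, whose levels up to $M$ agree with those of $Z^a(t_0)$, and suppose that $\|z(t_0)\|\le\delta_0$. Then the solution is smooth on $[t_0,T)\times\R^2$ and satisfies \eqref{boot}. The choices of $N,M,\delta_0,s_0$ are locally uniform in the solution of the modulation equations.
\end{proposition}

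\subsection{The source terms}

\begin{lemma}\label{source}
The residual $\cR$ is supported in $|x|\le2$, and $r|\cR|_*\le C_M\,r^{2\kappa}\phi_1^{(M-5)/2}$.
\end{lemma}

\begin{proof}
We first show that, with constants depending on $M$,
\begin{equation}\label{resid}
\cR_\theta=\cO(r^{-1+2\kappa}),\qquad \cR_u=\cO(r^{\al-2+2\kappa}),\qquad \cR_\psi=\cO(r^{2\beta-1+2\kappa}).
\end{equation}
For $|Y|\le2$ we use the variables \eqref{ansatz}. By \eqref{jetconv}, the function \eqref{approx} differs from a steady solution of \eqref{limit} by $O(s^{2\kappa})$. The same is true of its $Y$-derivatives and of their first $\tau$-derivatives. The system \eqref{ss} differs from \eqref{limit} by $O(s^{2\kappa})$. This gives \eqref{resid} there.

For $|Y|\ge2$ and $|x|\le1$ we have $Z^a=\bar Z$. The one-dimensional equations hold for each fixed $x_2$, so only the following terms remain:
\begin{align*}
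\cR_\theta&=\sigma x_2\pa_2\bar\theta+\sigma=\cO(1),&
\cR_{u,1}&=\sigma x_2\pa_2\bar u_1+e^{-\bar\theta}\pa_1\bar\psi\,\pa_2^2\bar\psi=\cO(r^{\al-1}),\\
\cR_\psi&=\sigma x_2\pa_2\bar\psi=\cO(r),&
\cR_{u,2}&=\sigma^2x_2+e^{-\bar\theta}\pa_2\bar\psi\,\Delta\bar\psi=\cO(r^{-1/6}).
\end{align*}
Compared with the exponents $-1$, $\al-2$, $2\beta-1$, $\al-2$, these gain $1$, $1$, $2-2\beta$, $\frac76-\beta$. All four gains exceed $2\kappa$. For $1\le|x|\le2$ we have $r\simeq1$, and all derivatives are bounded. This proves \eqref{resid}.

The levels of \eqref{approx} up to $M$ solve the modulation equations. Hence $\cR_\theta$, $\cR_u$ and $\cR_\psi$ vanish at the origin together with their derivatives up to the orders $M$, $M+1$ and $M+2$, respectively. The norm $|\cR|_*$ involves at most $6$, $7$ and $8$ derivatives of them. Taylor's theorem in $Y$ supplies the factor $\phi_1^{(M-5)/2}$.
\end{proof}

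\subsection{Energy estimates}

Applying seven derivatives to the second equation of \eqref{diff} produces seven derivatives of $\vartheta$, which $|z|_*$ does not control. We absorb them into the magnetic variable. For $|\nu|\le6$ and $n=1,2$, let
\begin{equation}\label{good}
g^{n,\nu}=\pa_n\pa^\nu g-J\,e_n\,\pa^\nu\vartheta .
\end{equation}
Define the energy density
\begin{equation}\label{density}
\mathsf e=\sum_{|\nu|\le6}r^{2[\nu]}\Big(|\pa^\nu\vartheta|^2+r^{8/3-2\al}e[\pa^\nu v,\pa^\nu g]+r^{8/3}\sum_{n=1}^2e[\pa_n\pa^\nu v,g^{n,\nu}]\Big).
\end{equation}
Under \eqref{boot} we have $\rho\simeq r^{-2/3}$ and $|J|\le Cr^{-4/3}$, so $\mathsf e\simeq|z|_*^2$.

\begin{lemma}\label{commute}
Assume \eqref{boot}, and let $|\nu|\le6$. The pair $(\pa^\nu v,\pa^\nu g)$ solves \eqref{model} with sources $(F_0,G_0)$, and the pair $(\pa_n\pa^\nu v,g^{n,\nu})$ solves it with sources $(F_n,G_n)$, where
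\[
r^{1+[\nu]}\Big(|D\pa^\nu\vartheta|+r^{1-\al}|F_0|+r^{4/3-\al}|G_0|+r|F_n|+r^{4/3}|G_n|\Big)\le C\big(|z|_*+r|\cR|_*\big).
\]
\end{lemma}

\begin{proof}
Fix a point, and let $a$ be the value of $r$ there. Measure $t,x_1,x_2$ in the units $a,a^\al,a^{1/2}$, and measure $\rho,u,h$ in the units $a^{-2/3},a^{\al-1},a^{\al-4/3}$. All powers of $r$ at the point become $1$. The equations keep their form, except that $\nabla$ is replaced by
\[
\nabla_\epsilon=(\pa_1,\epsilon\pa_2),\qquad \epsilon=a^{\al-1/2}\le1 .
\]
The same replacement applies to the derivative $\pa_n$ in \eqref{good}, but not to $\pa^\nu$. Thus $|z|_*$ controls six derivatives of $\vartheta$, $v$, $g$, $\nabla_\epsilon v$ and $\nabla_\epsilon g$. By \eqref{barbounds} and \eqref{corr}, the functions $\theta^a$, $h^a$, $u_1^a$ and $\epsilon u_2^a$ are bounded together with eight derivatives, and $\nabla_\epsilon u^a$ together with seven. The component $u_2^a$ enters the differentiated equations only through $\epsilon u_2^a$ and $\nabla_\epsilon u^a$.

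Apply $\pa^\nu$ to the three equations \eqref{diff}, and apply $\pa_n\pa^\nu$ to the last two. In the equation for $\pa_n\pa^\nu v$, the terms in which all the derivatives fall on $\vartheta$ add up to
\[
-e^{-\theta}h\,(\dv g+\dv h^a)\,\pa_n\pa^\nu\vartheta=-e^{-\theta}h\,J\,\pa_n\pa^\nu\vartheta
\]
on the left side. Together with $e^{-\theta}h\dv\pa_n\pa^\nu g$, they give
\[
e^{-\theta}h\dv g^{n,\nu}+e^{-\theta}h\,\pa_nJ\,\pa^\nu\vartheta .
\]
The first term belongs to \eqref{model}, and the second is bounded by $C|z|_*$.

The derivatives of the residual are bounded by $C|\cR|_*$. Every other term outside the left side of \eqref{model} is a bounded coefficient times a nonempty product of derivatives of $z$, with at most eight derivatives in total. A factor $\vartheta$ carries at most six of them. A factor $v$ or $g$ carries at most seven, and if it carries seven, then one of them is a component of $\nabla_\epsilon$. So the highest factor is bounded by $C|z|_*$. Each of the other factors carries at most four derivatives and is bounded by \eqref{boot}.

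It remains to replace $\pa_n\pa^\nu g$ by $g^{n,\nu}$ in the third equation. This adds the terms $DJ\,\pa^\nu\vartheta$ and $J\,D\pa^\nu\vartheta$. We have just estimated $D\pa^\nu\vartheta$. The divergence of $Dh=-h_l\nabla u_l$ expresses $DJ$ through $h$, $\nabla h$, $\nabla u$ and $\nabla^2u$, so $DJ$ is bounded.
\end{proof}

\subsection{Proof of Proposition \ref{bootprop}}

By Lemma \ref{lwp} there is a smooth symmetric solution for a short time. Its levels solve the modulation equations, so those up to $M$ agree with the levels of $Z^a$ for as long as it exists. Hence $|z|_*=O(|x|^{M-5})$ near the origin, and the same holds for $\pa_tz$. Since $e^{N\omega}\le2^N\phi_1^{-N/(2\al)}$ and $M\ge N+6$, the energy
\[
\mathcal E=\int\mathsf e\,\mathsf w\,dx
\]
is finite, and no boundary term arises at the origin in Lemma \ref{energy}.

For small $\delta_0$, the inequality \eqref{sob} shows that \eqref{boot} holds at $t_0$ with a factor $\frac12$. Suppose that \eqref{boot} holds on $[t_0,t]$. We apply Lemma \ref{energy} to each pair in \eqref{density}, with weight $\mathsf w$ times the corresponding power of $r$. For $\pa^\nu\vartheta$ we use the analogous transport identity. The derivatives of the powers of $r$ are controlled by the first bound of Lemma \ref{damping}. With \eqref{coef}, Lemma \ref{commute} and the Cauchy--Schwarz inequality, we obtain
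\[
\frac{d\mathcal E}{dt}\le\int\Big(N\big(D\omega+c|\nabla\omega|\big)+\frac{C_1}{r}\Big)\mathsf e\,\mathsf w\,dx+\int r^{-1}\big(r|\cR|_*\big)^2\mathsf w\,dx .
\]
The constant $C_1$, like $c_0$ in Lemma \ref{damping}, is independent of $N$ and $M$. We fix $N\ge C_1/c_0$, and then an even $M\ge N+6$. The first integral is now at most $CN\mathcal E$. By Lemma \ref{source}, the second is at most
\[
C_M\int_{|x|\le2}r^{-1+2\kappa-\al-1/2}\,dx\le C_Ms^{-1+2\kappa},
\]
because $r\ge s$ and the set $\{r\le a,\ |x|\le2\}$ has area at most $Ca^{\al+1/2}$. Gronwall's inequality gives
\[
\|z(t)\|^2\le Ce^{CNs_0}\big(\delta_0^2+C_Ms_0^{2\kappa}\big).
\]
Choose $\delta_0$ small, and then $s_0$ small. Then \eqref{sob} yields $|z|_4\le\frac12r^\kappa$ on $[t_0,t]$. By continuity, \eqref{boot} holds as long as the solution exists and $t<T$. It bounds $Z$ in $C^4$ on compact subintervals of $[t_0,T)$. So the solution exists on all of $[t_0,T)$, by Lemma \ref{lwp}. \qed

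\section{Proof of the main theorems}\label{sec6}

\begin{proof}[Proof of Theorem \ref{thm2}]
Lemma \ref{level0}, \eqref{params} and Proposition \ref{jets} provide $T$, the forms $K_1,K_2$ and the parameters $\bp$. Take $N,M,\delta_0,s_0$ from Proposition \ref{bootprop}. They can be chosen uniformly for a neighborhood of the given solution of the modulation equations. Fix $t_0>0$ with $T-s_0<t_0<T$.

\underline{Step 1: the development up to $t_0$.} Suppose that a smooth solution has been constructed near the origin up to a time $t'\in[0,t_0]$. The scaling
\[
(\theta,u,\psi)(t,x)\mapsto\big(\theta,\varepsilon^{-1}u,\varepsilon^{-2}\psi\big)(t,\varepsilon x)
\]
preserves \eqref{main}. As $\varepsilon\to0$, the rescaled data at time $t'$ converge in $C^\infty_{\rm loc}$ to \eqref{affine}. For small $\varepsilon$, their product with $\chi$ is therefore bounded in $H^4$ by a constant independent of $t'$. Lemma \ref{lwp} extends the solution near the origin by a time step independent of $t'$.

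After finitely many steps we have a smooth solution in a neighborhood of $[0,t_0]\times\{0\}$. There $|u|+c\le A|x|$ for some $A$. Apply Lemma \ref{unique} with $\Gamma=-\log|x|-At$. It shows that the solution is unique on
\[
\Omega_1=\{0\le t\le t_0,\ |x|<ae^{-At}\}
\]
for small $a>0$.

\underline{Step 2: proof of (ii).} At time $t_0$, take the data
\[
(\theta^a,u^a,\psi^a)+\chi(x/\varepsilon)\big(\theta-\theta^a,\ u-u^a,\ \psi-\psi^a\big).
\]
They are symmetric and compactly supported. The levels of the difference vanish up to $M$. So the remainder satisfies $|z|_*\le C|x|^{M-5}$ uniformly in $\varepsilon$, with $C$ now depending on $t_0$ and the data, and it is supported in $|x|\le2\varepsilon$. Hence $\|z(t_0)\|\le\delta_0/2$ for small $\varepsilon$. Proposition \ref{bootprop} and \eqref{corr} give (ii).

\underline{Step 3: proof of (i).} For the solution of Step 2, put
\[
\Gamma=\omega-a'\log r-A't .
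\]
By Lemma \ref{damping}, $D\Gamma+c|\nabla\Gamma|\le0$ if $a'>0$ is small and $A'$ is large. For large $L$, the set $\Omega_2=\{t_0\le t<T,\ \Gamma>L\}$ is bounded. Its slice at time $t_0$ shrinks to the origin as $L\to\infty$. Fix $L$ so that this slice lies in $\Omega_1\cap\{|x|<\varepsilon\}$, where the data of Step 2 agree with the development. By Lemma \ref{unique}, $\Omega=\Omega_1\cup\Omega_2$ is a domain of determinacy for the original data. It contains $[0,T)\times\{0\}$. Since $\omega\ge0$, it also contains $\{t<T,\ r<r_0\}$ for small $r_0$. This proves (i).

\underline{Step 4: proof of (iii).} Let $M_0=M+4$, and let $Z'$ be symmetric data at time $t_0$ that tend in $H^{M_0}$ to those of Step 2. The levels of $Z'$ up to $M$ converge. The inequalities \eqref{H} are strict at $t_0$. So Proposition \ref{jets} applies to $Z'$ and gives parameters $\bp'\to\bp$. The corresponding functions \eqref{approx} converge in $H^{M_0}$ at time $t_0$, and the ratios of the corresponding weights tend to $1$ uniformly.

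The new remainder $z'$ and the old remainder $z$ both have vanishing levels up to $M$. Moreover $z'-z\to0$ in $H^{M_0}\subset C^{M+2}$. By Taylor's theorem, $\|z'(t_0)\|\to\|z(t_0)\|\le\delta_0/2$. Hence Proposition \ref{bootprop} applies to $Z'$ once it is close enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Choose a level $0$ satisfying \eqref{H}, and a level $2$ with $K_1,K_2>0$. This is possible because the two forms are independent. Take the neighborhood from Theorem \ref{thm2}(iii), and shift $t_0$ to $0$.

At the origin we have $J=\xi^{-2}-\eta^{-2}$ and $\rho=m/(\xi\eta)$, and the separatrices meet at the angle $2\arctan(\xi/\eta)$. The three rates follow from Lemma \ref{level0}. Since $\al>\frac43$, the bounds \eqref{asymp} and \eqref{barbounds} show that $u$ and $B$ are bounded. They also give the $C^4$ bound away from the origin, where $r$ is bounded below. On bounded sets of $Y$ we have $r\simeq s$, so \eqref{asymp} gives
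\[
s^{4/3}J=\pa_1^2\bar\Psi(Y)+O(s^\kappa).
\]
The function $\pa_1^2\bar\Psi$ depends on $\lambda$, $\ell$ and $k$ only through a constant factor and dilations of $Y_1$ and $Y_2$.
\end{proof}

\appendix

\section{Local existence and uniqueness}

We use the following classical theorem \cite{Ka,Ma}. Consider a system $\pa_t\mathcal Z+A^j(\mathcal Z)\pa_j\mathcal Z=f(\mathcal Z)$ on $\R^2$ with smooth coefficients, with $f(0)=0$, and with a smooth positive definite symmetrizer. For data in $H^\infty$ it has a unique solution in $H^\infty$. The time of existence is bounded below in terms of the $H^3$ norm of the data, and the solution continues as long as its $W^{1,\infty}$ norm is bounded.

\begin{lemma}\label{lwp}
For data $Z\in H^\infty(\R^2)$, the system \eqref{main} has a unique solution in $H^\infty$. Its time of existence is bounded below in terms of the $H^4$ norm of the data, and it continues as long as $Z$ is bounded in $C^2$. The symmetry \eqref{sym} is preserved.
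\end{lemma}

\begin{proof}
Introduce new unknowns $u^n$ and $h^n$, with initial values $\pa_nu$ and $\pa_nh$, and put $\mathsf J=h^j_j$. Consider
\begin{gather*}
D\theta=-u^j_j,\qquad Du+e^{-\theta}h\dv h=0,\qquad Dh+h_l\nabla u_l=0,\\
Du^n+e^{-\theta}h\big(\dv h^n-\mathsf J\,\pa_n\theta\big)=-u^n_ju^j-e^{-\theta}\mathsf Jh^n,\\
Dh^n+h_l\nabla u^n_l=-u^n_jh^j-h^n_lu^j_le_j .
\end{gather*}
This system is symmetrized by the positive quadratic form
\[
|\dot\theta|^2+e^\theta|\dot u|^2+|\dot h|^2+\sum_n\Big(e^\theta|\dot u^n|^2+|\dot h^n-\mathsf Je_n\dot\theta|^2\Big),
\]
where dots denote variations. So the theorem above applies.

Differentiate the equations for $u$ and $h$, and subtract them from those for $u^n$ and $h^n$. The pairs $(u^n-\pa_nu,\ h^n-\pa_nh)$ then solve a linear homogeneous system whose principal part is the symmetric one in \eqref{model}. Hence they vanish, and $D\theta=-\dv u$. Finally $D\curl h=-(\dv u)\curl h$, so $h$ remains a gradient. Its potential can be chosen to satisfy $D\psi=0$. The symmetry follows from uniqueness.
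\end{proof}

\begin{lemma}\label{unique}
Let $Z$ be a smooth solution on $\{\Gamma>L\}$. Here $\Gamma$ is locally Lipschitz for $x\ne0$, tends to $+\infty$ as $x\to0$, and satisfies $D\Gamma+c|\nabla\Gamma|\le0$. Suppose that the sets $\{\Gamma\ge L'\}$, $L'>L$, are compact over compact time intervals. Then every smooth solution on $\{\Gamma>L\}$ with the same initial data equals $Z$.
\end{lemma}

\begin{proof}
The difference $(\vartheta,v,g)$ of the two solutions solves \eqref{diff} with zero residual. As in Lemma \ref{commute}, the pairs $(v,g)$ and $(\pa_nv,g^{n,0})$ solve \eqref{model}. Their sources, and also $D\vartheta$, are bounded on compact sets by
\[
C\big(|\vartheta|+|v|+|g|+|\nabla v|+|\nabla g|\big).
\]
Apply Lemma \ref{energy} with $w=f(\Gamma)$, where $f$ is smooth and nondecreasing, vanishes on $(-\infty,L']$, and is constant near $+\infty$. Then $Dw+c|\nabla w|\le0$, and Gronwall's inequality shows that the difference vanishes where $w>0$. Now let $L'\downarrow L$.
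\end{proof}

\end{document}
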